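\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\sloc}{\mathrm{sloc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spectral multipliers on Métivier groups and beyond]{Spectral multipliers on Métivier groups: the range of $p$, and a counterexample in step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a Métivier group with layers of dimensions $d_1,d_2$, and let $d=d_1+d_2$. We prove an $L^p$ spectral multiplier theorem with the sharp order $s>d(1/p-1/2)$ for $1<p\le 2(3d_1-d_2+1)/(3d_1-d_2+5)$. This enlarges the known range on every Métivier group, including the Heisenberg groups. We also disprove two natural extensions. On every Métivier group the theorem fails for $2d_1/(d_1+1)<p<2$, and the analogue of the Bochner--Riesz conjecture is false. On the free two-step group with four generators it fails for $1<p<3/2$. The sharp Mikhlin--Hörmander threshold of this ten-dimensional group is $6$, which exceeds half the topological dimension.
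\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral multipliers for sub-Laplacians}
Let $G$ be a two-step stratified Lie group with Lie algebra $\g=\g_1\oplus\g_2$, and put $d_j=\dim\g_j$. Its topological dimension is $d=d_1+d_2$ and its homogeneous dimension is $Q=d_1+2d_2$. A basis $X_1,\dots,X_{d_1}$ of $\g_1$ determines the left-invariant sub-Laplacian $L=-\sum_jX_j^2$. Fix a nonzero $\eta\in C_c^\infty(0,\infty)$ and let
\[
\|F\|_{L^2_{s,\sloc}}=\sup_{t>0}\|F(t\,\cdot)\eta\|_{L^2_s(\R)},
\]
where $L^2_s$ is the Sobolev space of order $s$. Define $L^\infty_{s,\sloc}$ in the same way. We study the estimate
\begin{equation}\label{eq:MH}
\|F(L)\|_{p\to p}\le C\|F\|_{L^2_{s,\sloc}}
\end{equation}
for bounded Borel functions $F$. By duality we may assume $p\le2$.

Let $\varsigma(L)$ be the infimum of the orders $s$ for which \eqref{eq:MH} holds for all $1<p<\infty$. Christ \cite{Ch91} and Mauceri and Meda \cite{MaMe90} proved $\varsigma(L)\le Q/2$. Müller and Stein \cite{MS94} and Hebisch \cite{He93} discovered that $\varsigma(L)=d/2$ on Heisenberg (type) groups. The same value is known in many other cases, for example when $d\le7$ or $d_2\le2$ \cite{MM14}. In general $d/2\le\varsigma(L)<Q/2$ \cite{MM16}. Whether $\varsigma(L)=d/2$ always holds has been an open problem; see \cite{HY26} for a recent account. For a fixed $p$, the condition $s\ge d(1/p-1/2)$ is necessary for \eqref{eq:MH} \cite{MMN23}.

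\subsection{Métivier groups}
Give $\g_1$ the inner product in which the $X_j$ are orthonormal, and identify $\g_2$ with $\R^{d_2}$. For $\mu\in\R^{d_2}$ define a skew-symmetric matrix $J_\mu$ by $\langle J_\mu x,x'\rangle=\mu\cdot[x,x']$. One calls $G$ a \emph{Métivier group} if $J_\mu$ is invertible for every $\mu\ne0$. This forces $d_2\le d_1-1$.

On these groups Niedorf \cite{Ni25} proved \eqref{eq:MH} for $s>d(1/p-1/2)$ and
\[
1<p\le\frac{2(d_2+1)}{d_2+3},
\]
with the smaller upper limits $17/12$ and $14/11$ when $(d_1,d_2)$ is $(8,6)$ or $(8,7)$. Groups of Heisenberg type need no exceptions \cite{Ni24}, and Singh \cite{Si26} has given a proof by square functions. This range is empty when $d_2=1$. For the standard sub-Laplacian on Heisenberg groups, Müller, Niedorf, Seeger and Stovall \cite{MNSS26} recently reached $p\le2(d_1+2)/(d_1+5)$. They observe that their range is governed by the first layer. They also ask for improvements on Métivier groups, where their wave parametrix is unavailable.

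Two further questions are raised in \cite{Ni25}. The first is whether the condition $s>\max\{d(1/p-1/2),1/2\}$ suffices for all $p$. The second is whether the order $d(1/p-1/2)$ persists outside the class of Métivier groups.

\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
Let $L$ be a sub-Laplacian on a Métivier group $G$, and let
\[
1\le p\le p_*:=\frac{2(3d_1-d_2+1)}{3d_1-d_2+5}.
\]
\begin{enumerate}
\item If $p>1$, then \eqref{eq:MH} holds for every $s>d(1/p-1/2)$.
\item If $\delta>d(1/p-1/2)-1/2$, then the operators $(1-tL)_+^\delta$, $t\ge0$, are bounded on $L^p(G)$, uniformly in $t$.
\end{enumerate}
\end{theorem}

We always have $p_*\ge2(d_1+1)/(d_1+3)$, which is strictly larger than each of the limits quoted above. For $(d_1,d_2)=(8,6)$ and $(8,7)$ we get $p_*=38/23$ and $18/11$. On the Heisenberg group $\mathbb H_k$ we get $6k/(3k+2)$ in place of $(4k+4)/(2k+5)$. If $d_1>3d_2+1$, then $p_*$ exceeds even the Stein--Tomas exponent $2(d+1)/(d+3)$ of the full dimension.

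The next result limits the possible range.

\begin{theorem}\label{thm:necessary}
Let $L$ be a sub-Laplacian on a Métivier group, and let $1\le p<2$.
\begin{enumerate}
\item If $\delta>0$ and $(1-L)_+^\delta$ is bounded on $L^p(G)$, then
\[
\delta\ge d\Big(\frac1p-\frac12\Big)-\frac12+\frac14\Big(1-2d_1\Big(\frac1p-\frac12\Big)\Big).
\]
\item Suppose that $p\le2d_1/(d_1+1)$ and that $(1-L)_+^\delta$ is bounded on $L^p(G)$ for all $\delta>d(1/p-1/2)-1/2$. Then
\[
\|\hat h\|_{L^p(S^{d_1-1})}\le C_\eps T^\eps\|h\|_p
\]
for all $\eps>0$ and all $h$ supported in a ball of radius $T\ge1$ in $\R^{d_1}$.
\end{enumerate}
\end{theorem}

The last term in (1) is positive exactly when $p>2d_1/(d_1+1)$. Since \eqref{eq:MH} gives the boundedness of $(1-L)^\delta_+$ for $\delta>s-1/2$, the first question has a negative answer on every Métivier group: the proposed condition is insufficient for $2d_1/(d_1+1)<p\le2d/(d+1)$.

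We do not settle the range $p_*<p\le2d_1/(d_1+1)$, not even on $\mathbb H_1$, where it is $6/5<p\le4/3$. By (2) and Tao's $\eps$-removal theorem \cite{Ta99}, a positive result in this whole range would imply the restriction conjecture for the sphere in $\R^{d_1}$. To our knowledge that conjecture is open for $d_1\ge4$.

Finally, Theorem~\ref{thm:main} does not extend to all two-step groups. Let $N_{4,2}$ be the free two-step group with $\g_1=\R^4$, $\g_2=\Lambda^2\R^4$ and $[x,x']=x\wedge x'$. Here $d=10$ and $Q=16$.

\begin{theorem}\label{thm:free}
Let $L$ be the standard sub-Laplacian on $N_{4,2}$.
\begin{enumerate}
\item If $1\le p<2$ and $\|F(L)\|_{p\to p}\le C\|F\|_{L^\infty_{s,\sloc}}$ for all bounded Borel functions $F$, then $s\ge13(1/p-1/2)-1/2$.
\item If $s>6$, then \eqref{eq:MH} holds for all $1<p<\infty$.
\end{enumerate}
In particular, $\varsigma(L)=6>d/2$.
\end{theorem}

The bound in (1) is larger than $d(1/p-1/2)$ whenever $p<3/2$.

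\subsection{Structure of the paper}
Section~\ref{sec:sketch} outlines the arguments, and Section~\ref{sec:packets} collects facts about twisted Laplacians. In Section~\ref{sec:reduction} we reduce Theorem~\ref{thm:main} to a weighted inequality on the first layer, which is proved in Sections~\ref{sec:decoupling} and~\ref{sec:two-ends}. Sections~\ref{sec:necessary} and~\ref{sec:free} contain the proofs of Theorems~\ref{thm:necessary} and~\ref{thm:free}.

\subsection{Notation}
From now on $n=d_1$ and $m=d_2$. We fix a small $\eps>0$. The dyadic number $R$ is large in terms of $\eps$, and
\[
K=\lceil R^\eps\rceil,\qquad\kappa=R^{\eps^2}.
\]
The symbols $\lesssim$ and $\sim$ hide constants that may depend on $G$, $L$ and $\eps$. We write $A\lessapprox B$ if $A\lesssim K^CB$, where $C$ depends only on the dimensions. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$, relative to the norm of the data in question.

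\section{Sketch of the proof}\label{sec:sketch}

As in \cite{MNSS26}, we prove a square function estimate, here for $e^{-itL}$ with $|t|\le R$ and $L\sim1$. As in \cite{Ni24,Ni25}, we localize the central frequency to $|\mu|\sim1/M$. The kernel is then concentrated where $|x|\lesssim M$ and $|u|\lesssim MR$. In \cite{Ni25} the second bound is obtained only in special cases, by differentiating eigenvalues and eigenprojections in $\mu$. Differentiating the propagator instead gives it on every Métivier group. The inequalities of Bernstein and Hölder in $u$ then cost exactly $R^{m(1/p-1/2)}$, and no restriction theorem on the center is needed.

What remains is a weighted $L^2$ estimate for the twisted Laplacians on $\R^n$, with one majorant for all $\mu$. We first control the weight by its norms on curved tubes. This is an analogue of an inequality of Carbery, Iliopoulou and Wang \cite{CIW24}, which comes from refined decoupling \cite{GIOW20}; see \cite{ILX22} for variable coefficients. We derive it directly from the theorem of Bourgain and Demeter \cite{BD15}.

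We then use Wolff's two-ends reduction \cite{Wo95} and a bush argument. Combining refined decoupling with two-ends estimates is the method of Wang and Wu \cite{WW24}; see also \cite{BHR26}. Here the trajectories through two given points, for all $\mu$ together, sweep out a set of dimension at most $m+1$. This leads to the exponent $p_*$. For $m=0$ it would be the exponent of Guth, Hickman and Iliopoulou \cite{GHI19} in odd dimensions.

Theorem~\ref{thm:necessary} follows Tao's deduction of restriction estimates from Bochner--Riesz estimates \cite{Ta99}, with stationary phase in Mehler's formula as in \cite{MM16}. The surface that appears is the cylinder $S^{n-1}\times\R^m$. A different failure of the expected index is known for the Hermite operator \cite{LR22}.

Theorem~\ref{thm:free} is due to the cone on which $J_\mu$ degenerates. Such cones already need special care in \cite{MM14}. Near the cone, part of the kernel travels to $|u|\sim R^2$, in a direction given by the plane $\ker J_\mu$. On $N_{4,2}$ these planes form a four-parameter family, and different planes give disjoint contributions.

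\section{Twisted Laplacians and wave packets}\label{sec:packets}

In exponential coordinates $G=\R^n\times\R^m$, with product
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']).
\]
Put $f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}\,du$, and let $\chi(\U)$ be the operator $f^\mu\mapsto\chi(\mu)f^\mu$. For a skew-symmetric matrix $J$ let
\[
D=-i\nabla,\qquad\Pi=D+\tfrac12Jx,\qquad H_J=|\Pi|^2.
\]
Then $(Lf)^\mu=H_\mu f^\mu$, where $H_\mu=H_{J_\mu}$, and $H_J\ge\|J\|$. With $|J|=(-J^2)^{1/2}$, Mehler's formula reads
\begin{equation}\label{eq:Mehler}
e^{-zH_J}\delta_0(x)=(4\pi z)^{-n/2}\det\Big(\frac{z|J|}{\sinh z|J|}\Big)^{1/2}e^{-\frac14\langle|J|\coth(z|J|)x,x\rangle}.
\end{equation}
It holds for $\operatorname{Re}z>0$, and for $z=it$ with $0<t\|J\|<\pi$. We also use Hulanicki's theorem \cite{Hu84}: the map from $F$ to the convolution kernel of $F(L)$ is continuous from $\mathcal S(\R)$ to $\mathcal S(G)$.

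Write $H=H_J$. A \emph{trajectory} is a solution $z(t)=(x_z(t),\xi_z(t))$ of the Hamiltonian system of $|\xi+\frac12Jx|^2$. With $v_z=\xi_z+\frac12Jx_z$ we have
\begin{equation}\label{eq:flow}
v_z(t)=e^{2tJ}v_z(0),\qquad x_z(t)=x_z(0)+2\int_0^te^{2sJ}\,ds\;v_z(0).
\end{equation}
The operators $e^{itH}\Pi e^{-itH}$ and $e^{itH}xe^{-itH}$ obey the same formulas. The trajectories form a vector space, and $|v_z-v_{z'}|$ is constant in time. The measure $dz=(2\pi)^{-n}dx\,dv$ does not depend on the time at which it is evaluated.

The Weyl operators $\pi(x,\xi)h(y)=e^{i\xi\cdot(y-x/2)}h(y-x)$ satisfy
\begin{equation}\label{eq:Galilei}
e^{-itH}\pi(z(0))=\pi(z(t))e^{-itH},
\end{equation}
and $\pi(z)\pi(z')$ is a unimodular multiple of $\pi(z+z')$; see \cite{Fo89}.

Let $\gamma$ be an $L^2$-normalized Gaussian and $\gamma_\ell=\ell^{-n/4}\gamma(\ell^{-1/2}\cdot)$, where $\ell\ge1$ and $\ell\|J\|\le1$. The \emph{wave packets of scale $\ell$ based at $t_0$} are
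\[
\phi_z(t)=e^{-i(t-t_0)H}\pi(z(t_0))\gamma_\ell.
\]
Every solution $g(t)=e^{-itH}g(0)$ has the expansion
\begin{equation}\label{eq:expansion}
g=\int c(z)\phi_z\,dz,\qquad c(z)=\langle g(t_0),\phi_z(t_0)\rangle,\qquad\|c\|_2=\|g(0)\|_2.
\end{equation}
Conversely, $\|\int c(z)\phi_z(t)\,dz\|_2\le\|c\|_2$ for every $c$. By \eqref{eq:Galilei} and scaling,
\begin{equation}\label{eq:packet}
\phi_z(t,y)=\ell^{-n/4}e^{i\varphi_z(t,y)}\,a\Big(\frac{t-t_0}{\ell},\frac{y-x_z(t)}{\ell^{1/2}}\Big),\qquad a(s,\cdot)=e^{-isH_{\ell J}}\gamma,
\end{equation}
where $\varphi_z=\xi_z(t)\cdot(y-x_z(t)/2)$. For $|s|\le3$, the function $a(s,\cdot)$ and its $s$-derivatives lie in bounded subsets of $\mathcal S(\R^n)$. From $\dot x_z=2v_z$ and $\dot\xi_z=Jv_z$ we get
\begin{equation}\label{eq:phase}
\nabla_y\varphi_z=v_z(t)-\tfrac12Jx_z(t),\qquad\partial_t\varphi_z=-|v_z|^2+Jv_z(t)\cdot(y-x_z(t)).
\end{equation}

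\section{Reduction of Theorem~\ref{thm:main} to a weighted inequality}\label{sec:reduction}

Until the end of Section~\ref{sec:two-ends}, $G$ is a Métivier group and
\[
q=\frac{3n+1-m}{2},\qquad\frac1r=\frac12-\frac1q.
\]
Thus $r$ is the dual exponent of $p_*$, and $q/2$ is dual to $r/2$. Since $m\le n-1$,
\begin{equation}\label{eq:numerology}
q-n-1=\frac{n-1-m}{2}\ge0,\qquad q+m\le2n.
\end{equation}
Fix $\psi\in C_c^\infty(1/3,3)$ with $0\le\psi\le1$ and $\psi=1$ on $[1/2,2]$.

\begin{proposition}\label{prop:square}
We have
\[
\Big\|\Big(\int_{-R}^R|e^{-itL}\psi(L)f|^2\,dt\Big)^{1/2}\Big\|_r\lessapprox R^{d/q}\|f\|_r.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{prop:square}]
Let $F$ be supported in $[1/2,2]$, so that $F(L)=\frac1{2\pi}\int\hat F(-t)e^{-itL}\psi(L)\,dt$. Split the integral dyadically and apply the Cauchy--Schwarz inequality in $t$. Since $\eps$ is arbitrary, duality gives
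\begin{equation}\label{eq:compact}
\|F(L)\|_{p\to p}\lesssim\|F\|_{L^2_s},\qquad s>d(1/p-1/2),
\end{equation}
for $p=p_*$. For $p=1$ this is known \cite{Ma12,Ni25}. Bilinear interpolation gives \eqref{eq:compact} for $1\le p\le p_*$. By dilation, $F$ may be supported in any fixed compact subset of $(0,\infty)$.

Now let $F$ be even and supported in $\{1/2\le|\lambda|\le2\}$, and let $F^{(\iota)}$ be its Littlewood--Paley piece at frequency $2^\iota$, $\iota\ge0$. We use \cite[Corollary 4.5]{Ni25}, which rests on \cite[Proposition I.22]{COSY16}. It gives both parts of the theorem provided that, for all $1\le p\le p_*$ and $s>d(1/p-1/2)$, there is $c>0$ with
\[
\|F^{(\iota)}(\sqrt L)\|_{p\to p}\lesssim2^{-c\iota}\|F\|_{L^2_s}.
\]
(The further requirement $s>1/2$ holds since $q\le2n$.) Split $F^{(\iota)}$ by an even bump function that vanishes near $0$ and equals $1$ on $\{1/4\le|\lambda|\le4\}$. To the compactly supported part we apply \eqref{eq:compact}, with an order slightly below $s$. The other part is an even Schwartz function with seminorms $O(2^{-\iota}\|F\|_2)$, and Hulanicki's theorem applies to it.
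\end{proof}

Since $\psi(H_\mu)=0$ for large $\mu$, we can write $\psi(L)=\sum_M\psi(L)\chi_M(\U)$, where $M$ is dyadic and $1\le M\le R$. Here $|\partial^\alpha\chi_M|\lesssim M^{|\alpha|}$, $|\chi_M|\le1$, and $\chi_M$ is supported in
\[
A_M=\{|\mu|\sim1/M\}\quad(M<R),\qquad A_R=\{|\mu|\lesssim1/R\}.
\]
We fix $M$. If $M<R$, then $\|J_\mu^{-1}\|\lesssim M$ on $A_M$ by the Métivier condition. In all cases, therefore,
\begin{equation}\label{eq:bounded}
\Big\|\int_0^te^{2sJ_\mu}\,ds\Big\|\lesssim M(1+|t|/R),\qquad\mu\in A_M.
\end{equation}

\begin{lemma}\label{lem:local}
For $|t|\le R$, the kernel $\K_t$ of $e^{-itL}\psi(L)\chi_M(\U)$ has negligible $L^1$-norm outside $\Omega=\{|x|\le KM,\ |u|\le K^2MR\}$.
\end{lemma}

\begin{proof}
Let $\|h\|_{(j)}$ be the sum of the norms $\|Yh\|_2$, where $Y$ runs over all products of at most $j$ components of $x/M$ and $D$. By \eqref{eq:flow} and \eqref{eq:bounded}, $e^{-itH_\mu}$ is bounded in each of these norms, uniformly for $\mu\in A_M$ and $|t|\le R$.

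The first and second $\mu$-derivatives of $H_\mu$ are bounded from $\|\cdot\|_{(j+2)}$ to $\|\cdot\|_{(j)}$, with norms $O(M)$ and $O(M^2)$. Higher derivatives vanish. Repeated use of Duhamel's formula
\[
\partial_\mu e^{-itH_\mu}=-i\int_0^te^{-i(t-s)H_\mu}(\partial_\mu H_\mu)e^{-isH_\mu}\,ds
\]
thus gives $\|(\partial_\mu^\alpha e^{-itH_\mu})h\|_{(j)}\lesssim(MR)^{|\alpha|}\|h\|_{(j+2|\alpha|)}$.

Now $\K_t^\mu=\chi_M(\mu)e^{-itH_\mu}k^\mu$, where $k\in\mathcal S(G)$ is the kernel of $\psi(L)$. By Plancherel's theorem in $u$,
\[
\|(x/M)^\beta(u/(MR))^\alpha\K_t\|_2\lesssim1\quad\text{for all }\alpha,\beta.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Let $\B\subset\R^n$ be the ball of radius $3KM$ about the origin.

\begin{proposition}\label{prop:weighted}
Let $w\ge0$ be supported in $\B$, with $\|w\|_{q/2}=1$. There is a function $W\ge0$ with $\|W\|_{L^{q/2}(\B)}\lessapprox R^{2n/q}$ such that
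\[
\int_{-R}^R\int w\,|e^{-itH_\mu}\psi(H_\mu)h|^2\,dy\,dt\le\int W|h|^2\,dy
\]
for all $\mu\in A_M$ and all $h\in L^2(\B)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:square}, given Proposition~\ref{prop:weighted}]
It suffices to estimate $Sf=(\int_{-R}^R|f*\K_t|^2dt)^{1/2}$. The set $\Omega$ is symmetric. Since $M\le R$, the product set $\Omega^4$ lies in a fixed Euclidean dilate of $\Omega$. Choose a maximal disjoint family of translates $g_j\Omega$. Then the sets $g_j\Omega^2$ cover $G$, and the sets $g_j\Omega^3$ have bounded overlap. By Lemma~\ref{lem:local} and left-invariance, we may assume that $f$ is supported in $\Omega^2$ and take the norm over $\Omega^3$.

By the inequalities of Minkowski and Bernstein in $u$, and Plancherel's theorem,
\[
\|Sf\|_{L^r(\Omega^3)}^2\lesssim M^{-2m/q}\Big\|\int_{A_M}\int_{-R}^R|e^{-itH_\mu}\psi(H_\mu)f^\mu|^2\,dt\,d\mu\Big\|_{L^{r/2}(\B)}.
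\]
Test the last norm against $w$. Since $W$ does not depend on $\mu$, the result is at most a constant times
\[
\int W(x)\|f(x,\cdot)\|_2^2\,dx\lessapprox R^{2n/q}(MR)^{2m/q}\|f\|_r^2,
\]
by Hölder's inequality in $x$ and in $u$. The powers of $M$ cancel.
\end{proof}

\section{A weighted decoupling estimate}\label{sec:decoupling}

Fix $w$ as in Proposition~\ref{prop:weighted} and $\mu\in A_M$, and write $J=J_\mu$, $H=H_\mu$. Let $K^6\le\ell\le M/K$. Since $\ell\|J\|\lesssim1/K$,
\begin{equation}\label{eq:chord}
|x_z(t)-x_z(t')|\sim|v_z||t-t'|\quad\text{for }|t-t'|\le3\ell.
\end{equation}
For an interval $I'$ with concentric triple $3I'$, put
\[
T_z(I')=\{y:\dist(y,x_z(3I'))<2K\ell^{1/2}\}.
\]

\begin{proposition}\label{prop:tubes}
Let $I'\subset[t_0,t_0+\ell]$ have length $\ell/K$, and let $\Lambda\ge1$. Let $Z$ be a measurable set of trajectories such that $1/4\le|v_z|\le2$, $|x_z(t_0)|\le R^3$ and
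\[
\ell^{1-(n+1)/q}\|w\|_{L^{q/2}(T_z(I'))}\le\Lambda\quad\text{for all }z\in Z.
\]
If $g=\int_Zc(z)\phi_z\,dz$, with wave packets of scale $\ell$ based at $t_0$, then
\[
\int_{I'}\int w|g|^2\,dy\,dt\lessapprox\Lambda\|c\|_2^2.
\]
\end{proposition}

We use the decoupling theorem \cite{BD15} in the following form. Let $\omega$ run over boundedly overlapping balls of radius $O(1/K)$ in a bounded subset of $\R^{n-1}$. Suppose that $f_\omega$ has Fourier support in $\{(\tau,\zeta):\zeta\in\omega,\ |\tau+|\zeta|^2|\lesssim K^{-2}\}$. Then
\begin{equation}\label{eq:BD}
\Big\|\sum_\omega f_\omega\Big\|_{L^r(\R^n)}^2\lesssim\kappa\sum_\omega\|f_\omega\|_{L^r(\R^n)}^2.
\end{equation}
This needs $2\le r\le2(n+1)/(n-1)$, which holds because $q\ge n+1$.

\begin{proof}
All measures and cardinalities below are bounded by fixed powers of $R$, so negligible errors can be summed. We omit them.

\smallskip
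(1) \emph{Fixing the speed.} By \eqref{eq:packet} and \eqref{eq:phase}, the $j$-th time derivative of $e^{it|v_z|^2}\phi_z(t,y)$ is $O(\ell^{-n/4-j/2})$. Let $\beta$ be a bump function adapted to $3I'$ and equal to $1$ on $I'$. Then the Fourier transform in $t$ of $\beta\phi_z$ is negligible outside $|\tau+|v_z|^2|\le\kappa\ell^{-1/2}$.

Split $Z$ into classes on which $|v_z|$ varies by at most $\ell^{-1/2}$. As $w$ does not depend on $t$, Plancherel's theorem shows that the classes are orthogonal up to a factor $O(\kappa)$. So we may assume that there is only one class, and estimate $\iint\tilde w|g|^2$, where $\tilde w(t,y)=\mathbf 1_{3I'}(t)w(y)$.

\smallskip
(2) \emph{Boxes.} For $\rho=K^{-j}$, $j\ge1$, let $\theta$ run over the cubes of side $\rho$ in the standard grid of $\R^n$. Let $Z_\theta=\{z\in Z:v_z(t_0)\in\theta\}$, and let $g_\theta$ be the corresponding part of $g$. If $Z_\theta$ is nonempty, fix one of its trajectories and call its position $x_\theta(t)$. A \emph{$\theta$-box} is a set
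\[
B=\{(t,y):|t-t_B|\le K^2\rho^{-2},\ |y-x_B(t)|\le K^2\rho^{-1}\},\qquad x_B=x_\theta+y_B.
\]
Here $(t_B,y_B)$ runs over a lattice for which the boxes cover $\R^{1+n}$ with bounded overlap. The dilate $AB$ is obtained by multiplying both bounds by $A$. Put
\[
\Phi_\theta=\sum_B\|\tilde w\|_{L^{q/2}(2B)}\|g_\theta\|_{L^r(2B)}^2,
\]
where we keep only boxes for which $2B$ meets the support of $\tilde w$. By Hölder's inequality, $\iint\tilde w|g|^2\lesssim K^n\sum_\theta\Phi_\theta$ for $\rho=1/K$.

\smallskip
(3) \emph{Decoupling on one box.} Suppose that $\lambda:=\rho^2\ell\ge K^6$, and let $\theta'$ run over the subcubes of $\theta$ of side $\rho/K$. We claim that
\begin{equation}\label{eq:one-box}
\|g_\theta\|_{L^r(2B)}^2\lesssim\kappa\sum_{\theta'}\|g_{\theta'}\|_{L^r(\kappa B)}^2.
\end{equation}
By \eqref{eq:flow}, $x_B$ is the position of a trajectory $z_B$. Apply $\pi(z_B(t))^{-1}$. By \eqref{eq:Galilei}, this turns $\phi_z$ into a constant multiple of $\phi_{z-z_B}$. Next translate $t_B$ to $0$ and rescale $(t,y)$ to $(\rho^2t,\rho y)$.

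Now $B=\{|t|,|y|\le K^2\}$, the packets have scale $\lambda$, the new matrix satisfies $\|J\|\le1/\lambda$, and $|v_z|\lesssim1$. The cubes $\theta'$ sort the vectors $v_z(0)$ into a rotated grid of side $1/K$. The old velocities at time $t_B$ are $V+\rho v_z(0)$, where $V$ belongs to $z_B$ and $|V|\sim1$. By step (1),
\[
|V\cdot v_z(0)|\lesssim\rho+\lambda^{-1/2}\lesssim1/K.
\]
So all $v_z(0)$ lie within $O(1/K)$ of the hyperplane $V^\perp$.

Packets with $|x_z(0)|>\kappa\lambda^{1/2}$ are negligible on $\kappa B$. For the others write
\[
\phi_z(t,y)=\lambda^{-n/4}e^{i(v_z(0)\cdot y-|v_z|^2t)}b_z(t,y).
\]
By \eqref{eq:packet} and \eqref{eq:phase}, the derivatives of $b_z$ of order $j$ are $O((\kappa\lambda^{-1/2})^j)$ on $\kappa B$, and $\kappa\lambda^{-1/2}\le(\kappa K^2)^{-1}$. Let $\chi$ be a bump function adapted to $\kappa B$ and equal to $1$ on $2B$. Then the Fourier transform of $\chi\phi_z$ is negligible outside the ball of radius $K^{-2}$ about $(-|v_z|^2,v_z(0))$.

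If $v'$ is the projection of $v_z(0)$ to $V^\perp$, then $|v_z|^2=|v'|^2+O(K^{-2})$. The projections of the relevant cubes $\theta'$ have bounded overlap. Hence \eqref{eq:BD} applies to the functions $\chi g_{\theta'}$, for each fixed value of the coordinate along $V$. Minkowski's inequality in that coordinate gives \eqref{eq:one-box}.

\smallskip
(4) \emph{Iteration.} We return to the original coordinates. The $\theta'$-boxes are longer than $B$ by a factor $K^2$ and wider by a factor $K$, and $|\dot x_\theta-\dot x_{\theta'}|\lesssim\rho$. Thus $\kappa B\subset2B'$ if the $\theta'$-box $B'$ contains the center of $B$. The sets $\kappa B$ overlap $O(\kappa^{n+1})$ times. Apply \eqref{eq:one-box}, and then Hölder's inequality with exponents $q/2$ and $r/2$ to the sum over the boxes $B$ belonging to one $B'$. This gives
\[
\Phi_\theta\lesssim\kappa^{n+2}\sum_{\theta'}\Phi_{\theta'}.
\]
After at most $1/\eps$ steps we reach $K^4\le\rho^2\ell<K^6$, with a total loss $O(K^{n+2})$.

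\smallskip
(5) \emph{The last scale.} The boxes now have length $O(\ell)$ and width $O(\ell^{1/2})$, and these bounds are sharp up to $K^4$. Let
\[
Z_B=\{z\in Z_\theta:|x_z(t_B)-x_B(t_B)|\le K\ell^{1/2}\}.
\]
The other packets of $g_\theta$ are negligible on $2B$. We have $|Z_B|\lessapprox1$, and each $z$ lies in $\lessapprox1$ of the sets $Z_B$. By \eqref{eq:packet} and the Cauchy--Schwarz inequality,
\[
\|g_\theta\|_{L^r(2B)}^2\lessapprox\ell^{-n/2}|B|^{2/r}\|c\|_{L^2(Z_B)}^2\lesssim\ell^{1-(n+2)/q}\|c\|_{L^2(Z_B)}^2.
\]
If $z\in Z_B$, then $|y-x_z(t)|<2K\ell^{1/2}$ on $2B$. For fixed $y$, \eqref{eq:chord} shows that this holds only on a set of times of measure $O(K\ell^{1/2})$. Therefore
\[
\|\tilde w\|_{L^{q/2}(2B)}\lessapprox\ell^{1/q}\|w\|_{L^{q/2}(T_z(I'))}.
\]
Multiplying the last two estimates and summing, we get $\sum_\theta\Phi_\theta\lessapprox\Lambda\|c\|_2^2$.
\end{proof}

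\section{Proof of the weighted inequality}\label{sec:two-ends}

Put $P=R/M$. If $M<K^7$, we can take $W=CR$. Indeed, $\psi(H_\mu)$ is a twisted convolution with $k^\mu$, so it is uniformly bounded from $L^2$ to $L^r$. Moreover $R|\B|^{2/q}\lessapprox R^{2n/q}$, as $q\le2n$.

Assume now that $M\ge K^7$. We use the scales $\ell=M/K^j$, $j\ge1$, and call $\ell$ \emph{large} if $\ell\ge K^6$.

\subsection{The majorant}
For large $\ell$ and $y_1,y_2\in\B$, let $S_\ell(y_1,y_2)$ be the set of all $y\in\B$ with the following property. There are $\mu\in A_M$, a trajectory $z$ of $H_\mu$ with $1/4\le|v_z|\le2$, and times $t_1,t_2\in[-2R,2R]$ such that
\[
\ell/K\le|t_2-t_1|\le3\ell,\qquad|x_z(t_i)-y_i|<2K\ell^{1/2},\qquad|x_z(0)-y|<KM\ell^{-1/2}.
\]
This is an open condition on $(y,y_1,y_2)$.

\begin{lemma}\label{lem:bush}
We have $|S_\ell(y_1,y_2)|\lessapprox M^nP^m\ell^{-(n-1-m)/2}$.
\end{lemma}

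\begin{proof}
Let $y,\mu,z,t_1,t_2$ be as above. Put $t'=t_2-t_1$, $\Delta=|y_2-y_1|$ and $e=(y_2-y_1)/\Delta$. Then $\Delta\sim|t'|$ by \eqref{eq:chord}. The matrix $\mathcal E(A)=\int_0^1e^{2sA}ds$ is invertible for small $A$, and \eqref{eq:flow} gives
\[
v_z(t_1)=\frac{\Delta}{2t'}\,\mathcal E(t'J_\mu)^{-1}e+O(K^2\ell^{-1/2}).
\]
We also have $x_z(0)=x_z(t_1)-2\int_0^{t_1}e^{-2sJ_\mu}ds\,v_z(t_1)$. Set $\mu'=t'\mu/\Delta$ and $a=t_1\Delta/t'$, so that $|\mu'|\sim|\mu|$ and $|a|\lesssim R$. By \eqref{eq:bounded}, $y$ lies within $O(K^2M\ell^{-1/2})$ of $y_1-M\Psi$, where
\[
\Psi=\frac1M\int_0^ae^{-2sJ_{\mu'}}\,ds\;\mathcal E(\Delta J_{\mu'})^{-1}e.
\]
It suffices to cover the possible values of $\Psi$ by $O(P^m\ell^{(m+1)/2})$ balls of radius $\ell^{-1/2}$.

If $M=R$, then $\Psi$ is a uniformly Lipschitz function of $(a/R,R\mu')$, which ranges over a bounded subset of $\R^{1+m}$. This gives the covering.

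If $M<R$, write $\mu'=\omega/(M\sigma)$ and $a=M\sigma\tau$, with $\omega\in S^{m-1}$, $\sigma\sim1$ and $|\tau|\lesssim P$. Then
\[
\Psi=\sigma(2J_\omega)^{-1}(1-e^{-2\tau J_\omega})\,\mathcal E\Big(\frac{\Delta}{M\sigma}J_\omega\Big)^{-1}e.
\]
The derivatives of $\Psi$ in $\sigma$ and $\tau$ are $O(1)$, and those in $\omega$ are $O(P)$. So $O(\ell^{1/2}\cdot P\ell^{1/2}\cdot(P\ell^{1/2})^{m-1})$ balls suffice.
\end{proof}

Let $\nu$ be the probability measure $w^{q/2}dy$. Define $V$ on $\B$ by
\[
V(y)^q=1+\sum_{\ell\text{ large}}\ell^{q-n-1}\,(\nu\times\nu)\{(y_1,y_2):y\in S_\ell(y_1,y_2)\}.
\]
This function does not depend on $\mu$. By Fubini's theorem, Lemma~\ref{lem:bush} and \eqref{eq:numerology}, $\int_\B V^q\lessapprox M^nP^m$. Hölder's inequality and \eqref{eq:numerology} then give
\[
\|PV\|_{L^{q/2}(\B)}\lessapprox M^{2n/q}P^{1+m/q}\le R^{2n/q}.
\]
We show that $W$ can be taken to be $PV$, times a factor $\lessapprox1$.

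Split $[-R,R]$ into $2KP$ intervals $I$ of length $M/K$. Split $h$ into $O(\log R)$ pieces on which $V$ has a fixed dyadic size. It then suffices to prove the following. If $\Lambda\ge1$ and $h$ is supported in $E=\{y\in\B:V(y)\le\Lambda\}$, then
\begin{equation}\label{eq:goal}
\int_I\int w\,|e^{-itH}\psi(H)h|^2\,dy\,dt\lessapprox\Lambda\|h\|_2^2,
\end{equation}
where $H=H_\mu$ for a fixed $\mu\in A_M$.

\subsection{Induction on scales}
For $\ell\ge K^5$, let $Z_\ell$ be the set of trajectories with
\[
\dist(x_z(0),E)<KM\ell^{-1/2},\qquad\dist(|v_z|,[1/2,7/4])<K\ell^{-1/2}.
\]
Let $\Gamma_\ell$ be the best constant in
\[
\int_I\int w\,\Big|\int_{Z_\ell}c(z)\phi_z\,dz\Big|^2dy\,dt\le\Gamma_\ell\|c\|_2^2.
\]
Here $I\subset[-R,R]$ is any interval of length $\ell$, and the packets have scale $\ell$ and are based at its left endpoint. By \eqref{eq:packet} and the Cauchy--Schwarz inequality, the inner integral has $L^\infty$-norm $O(\|c\|_2)$. Its $L^2$-norm in $y$ is at most $\|c\|_2$. Hence $\Gamma_\ell\lesssim\ell$.

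\begin{lemma}\label{lem:induction}
For large $\ell$ we have $\Gamma_\ell\lesssim\Gamma_{\ell/K}+K^C\Lambda$.
\end{lemma}

\begin{proof}
Split $I$ into $K$ intervals $I'$ of length $\ell'=\ell/K$. For $z\in Z_\ell$, let $I_z$ be the first of them that maximizes $\nu(T_z(I'))$. Put
\[
Z(I')=\{z\in Z_\ell:\dist(I',I_z)\le3\ell'\}.
\]
On $I'$ we treat the packets outside and inside $Z(I')$ separately.

Let $z\in Z_\ell\setminus Z(I')$, and choose $y\in E$ with $|x_z(0)-y|<KM\ell^{-1/2}$. The intervals $3I'$ and $3I_z$ are at distance at least $\ell'$. Thus $y\in S_\ell(y_1,y_2)$ for all $y_1\in T_z(I')\cap\B$ and $y_2\in T_z(I_z)\cap\B$. It follows that
\[
\ell^{q-n-1}\nu(T_z(I'))^2\le\ell^{q-n-1}\nu(T_z(I'))\,\nu(T_z(I_z))\le V(y)^q\le\Lambda^q.
\]
This is the hypothesis of Proposition~\ref{prop:tubes}. After summing over $I'$, these packets contribute $\lessapprox\Lambda\|c\|_2^2$.

Next expand $\int_{Z(I')}c(z)\phi_z\,dz$ by \eqref{eq:expansion} into packets of scale $\ell'$, based at the left endpoint $t'$ of $I'$. The new coefficient $c'$ satisfies $\|c'\|_2\le\|c\|_{L^2(Z(I'))}$. By \eqref{eq:packet}, the inner product of an old packet $z$ and a new packet $z'$ is
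\[
O\Big(\big(1+\ell^{-1/2}|x_z(t')-x_{z'}(t')|+\ell'^{1/2}|\xi_z(t')-\xi_{z'}(t')|\big)^{-N}\Big).
\]
If both scaled differences are at most $\kappa$, then \eqref{eq:flow} and \eqref{eq:bounded} give
\[
|v_z-v_{z'}|\lesssim\kappa\ell'^{-1/2},\qquad|x_z(0)-x_{z'}(0)|\lesssim\kappa M\ell'^{-1/2}.
\]
Since $K\ell^{-1/2}=K^{1/2}\ell'^{-1/2}$, this implies $z'\in Z_{\ell'}$. So $c'$ has negligible $L^1$-norm outside $Z_{\ell'}$. That part can be dropped, because the packets are uniformly bounded in $L^r$.

The rest contributes at most $\Gamma_{\ell'}\|c\|_{L^2(Z(I'))}^2$. Each $z$ lies in at most nine of the sets $Z(I')$, and the lemma follows.
\end{proof}

Iterating at most $1/\eps$ times, down to a scale below $K^6$, we get $\Gamma_{M/K}\lessapprox\Lambda$.

\subsection{Proof of \eqref{eq:goal}}
Let $\ell=M/K$, and expand $e^{-itH}\psi(H)h$ by \eqref{eq:expansion} at the left endpoint $t_0$ of $I$. The coefficient is $c(z)=\langle h,\psi(H)\phi_z(0)\rangle$, and $\|c\|_2\le\|h\|_2$. It remains to show that $c$ has negligible $L^1$-norm outside $Z_\ell$.

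Conjugation by $\pi(z(t_0))$ turns $H-|v_z|^2$ into $2v_z(t_0)\cdot\Pi+|\Pi|^2$. Therefore $\|(H-|v_z|^2)^N\phi_z(0)\|_2\lesssim((1+|v_z|)\ell^{-1/2})^N$, and the spectral theorem gives
\[
\|\psi(H)\phi_z(0)\|_2\lesssim\big(1+\ell^{1/2}\dist(|v_z|,[1/2,7/4])\big)^{-N}.
\]
By \eqref{eq:flow}, \eqref{eq:Galilei} and \eqref{eq:bounded},
\[
\big\||y-x_z(s)|^N\phi_z(s)\big\|_2\lesssim\big((1+|s|)M\ell^{-1/2}\big)^N.
\]
Now $\psi(H)\phi_z(0)$ is the integral of $\phi_z(s)$ against a Schwartz function of $s$, and $|x_z(s)-x_z(0)|\le2|s||v_z|$. Hence
\[
\big\||y-x_z(0)|^N\psi(H)\phi_z(0)\big\|_2\lesssim\big((1+|v_z|)M\ell^{-1/2}\big)^N.
\]
Since $h$ is supported in $E$, these two bounds for $\psi(H)\phi_z(0)$ together give
\[
|c(z)|\lesssim\big(1+\ell^{1/2}\dist(|v_z|,[1/2,7/4])+\ell^{1/2}M^{-1}\dist(x_z(0),E)\big)^{-N}\|h\|_2
\]
for every $N$. This proves \eqref{eq:goal}, and with it Proposition~\ref{prop:weighted} and Theorem~\ref{thm:main}. \qed

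\section{A necessary condition}\label{sec:necessary}

We prove Theorem~\ref{thm:necessary}. In this section $1/q=1/p-1/2$. Suppose that $(1-L)_+^\delta$ is bounded on $L^p$. Choose bump functions $\beta$ on $\R$ and $\chi$ on $\R^m$ with small supports and $\beta(1)=\chi(0)=1$. Put
\[
F(\lambda)=\int e^{-iR\tau(\lambda-1)}\beta(\tau)\,d\tau.
\]
The Weyl fractional derivative $\tilde F$ of $F$ of order $\delta+1$ has the form $R^{\delta+1}F_0(R(\lambda-1))$ with $F_0\in\mathcal S(\R)$. We have $F(L)=c_\delta\int_0^\infty\tilde F(s)(s-L)_+^\delta\,ds$. By dilation invariance, and since $\chi(R\U)$ is uniformly bounded on $L^p$,
\begin{equation}\label{eq:subordination}
\|F(L)\chi(R\U)\|_{p\to p}\lesssim R^\delta.
\end{equation}

Let $\K$ be the kernel of this operator. By \eqref{eq:Mehler},
\[
\K(Ry,R^2\zeta)=R^{-n/2-m}\iint e^{iR\Phi}A_0(\tau,\mu)\beta(\tau)\chi(\mu)\,d\tau\,d\mu,
\]
where $A_0$ is smooth and nonzero, and
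\begin{align*}
\Phi&=\tau+\mu\cdot\zeta+\tfrac14\langle|J_\mu|\cot(\tau|J_\mu|)y,y\rangle\\
&=\tau+\mu\cdot\zeta+\frac{|y|^2}{4\tau}-\frac{\tau}{12}|J_\mu y|^2+O(|\mu|^4).
\end{align*}
For $(y,\zeta)=(2e_1,0)$, the point $(\tau,\mu)=(1,0)$ is critical. It is nondegenerate by the Métivier condition. For $(y,\zeta)$ near $(2e_1,0)$, stationary phase gives
\[
\K(Ry,R^2\zeta)=R^{-m-(d+1)/2}\big(A(y,\zeta)e^{iR\varphi(y,\zeta)}+O(1/R)\big).
\]
Here $A$ is smooth and nonzero, and $\varphi$ is the critical value. From now on $(\tau,\mu)$ denotes the critical point. Then $\nabla_\zeta\varphi=\mu$ and $\nabla_y\varphi=\frac12|J_\mu|\cot(\tau|J_\mu|)y$.

Let $h$ be supported in $\{|x|\le T\}$, where $1\le T\le R^{1/2}$, and let $f(x,u)=h(x)\mathbf 1_{\{|u|\le R\}}$. We have
\[
(x,u)^{-1}(Ry,R^2\zeta)=(Ry-x,\,R^2\zeta-u-\tfrac R2[x,y]).
\]
For $(x,u)$ in the support of $f$, the phase of $\K$ at this point is
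\[
R\varphi(y,\zeta)-x\cdot\omega-\mu\cdot u/R+O(T^2/R),\qquad\omega=\tfrac12\big(|J_\mu|\cot(\tau|J_\mu|)-J_\mu\big)y.
\]
As $\mu$ is small, it follows that
\begin{equation}\label{eq:far-field}
f*\K(Ry,R^2\zeta)=R^{-(d+1)/2}\big(A_1\hat h(\omega)+O(T^2R^{-1}\|h\|_1)\big),\qquad|A_1|\sim1.
\end{equation}

Since $J_\mu$ is skew-symmetric and commutes with $|J_\mu|$,
\[
|\omega|^2=\tfrac14\langle|J_\mu|^2\sin^{-2}(\tau|J_\mu|)y,y\rangle=1-\partial_\tau\Phi=1.
\]
Also $\omega=y/|y|$ when $\zeta=0$. Thus $(y,\zeta)\mapsto\omega$ is a submersion to $S^{n-1}$ near $(2e_1,0)$. Choose a small neighborhood that is a product in submersion coordinates, and let the cap $\Sigma_0$ be its image. For $\Sigma\subset\Sigma_0$, integrate the $p$-th power of \eqref{eq:far-field} over the preimage of $\Sigma$. The dilation contributes $R^{Q/p}$, and $\|f\|_p\sim R^{m/p}\|h\|_p$. By \eqref{eq:subordination} we obtain
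\begin{equation}\label{eq:transfer}
\|\hat h\|_{L^p(\Sigma)}\lesssim R^{\delta-d/q+1/2}\|h\|_p+T^2R^{-1}|\Sigma|^{1/p}\|h\|_1.
\end{equation}

For (1), take $T=cR^{1/2}$ with $c$ small. Let $h$ be $e^{ix_1}$ times the indicator function of a centered tube in the direction $e_1$, of length $T$ and width $T^{1/2}$. Then $|\hat h|\gtrsim\|h\|_1$ on a cap $\Sigma$ of measure $\sim T^{-(n-1)/2}$. The last term of \eqref{eq:transfer} can be absorbed, and
\[
R^{\delta-d/q+1/2}\gtrsim T^{\frac{n+1}{2}(1-\frac1p)-\frac{n-1}{2p}}=T^{\frac12(1-\frac{2n}{q})}.
\]
Letting $R\to\infty$ gives (1).

For (2), take $R\sim T^{n+2}$ and $\Sigma=\Sigma_0$. The last term of \eqref{eq:transfer} is then $O(\|h\|_p)$. Choose $\delta$ close to $d/q-1/2$ and use finitely many rotations. \qed

\section{The free two-step group on four generators}\label{sec:free}

Let $G=N_{4,2}$. Write $x=(x',x'')\in\R^2\times\R^2$ and $\mu=(a,B,c)$, where
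\[
J_\mu=\begin{pmatrix}aJ_0&-B^\top\\B&cJ_0\end{pmatrix},\qquad J_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The dual coordinates are $u=(u_a,u_B,u_c)$, so $u_c$ is the coefficient of $e_3\wedge e_4$. The group $SO(4)$ acts on $G$ by automorphisms that preserve $L$, and hence all kernels of operators $F(L)$. For $1\le M_1\le M_2\le R$ put
\[
E(M_1,M_2)=\{|x'|\le KM_1,\ |x''|\le KM_2,\ |u_a|+|u_B|\le KRM_1,\ |u_c|\le KRM_2\}.
\]

\begin{lemma}\label{lem:free}
Let $k\in\mathcal S(G)$, and let $|\partial^\alpha\chi|\lesssim R^{|\alpha|}$ for all $\alpha$. Assume that on the support of $\chi$:
\begin{itemize}
\item $|a|\lesssim1/M_1$ and $|B|+|c|\lesssim1/M_2$;
\item $|a|\gtrsim1/M_1$, unless $M_1\sim R$;
\item $\|J_\mu^{-1}\|\lesssim M_2$, unless $M_2\sim R$.
\end{itemize}
Then for $|t|\le2R$, the function $e^{-itL}\chi(\U)k$ has negligible $L^1$-norm outside $E(M_1,M_2)$.
\end{lemma}

\begin{proof}
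We follow the proof of Lemma~\ref{lem:local}, with the norms $\|\cdot\|_{(j)}$ built from $x'/M_1$, $x''/M_2$ and $D$. Let $Y=\int_0^te^{2sJ_\mu}ds$, and let $Y'$ and $Y''$ be its first two and last two rows. Then $\|Y\|\lesssim M_2$. The identity $2J_\mu Y=e^{2tJ_\mu}-1$ gives $aJ_0Y'-B^\top Y''=O(1)$. Hence $\|Y'\|\lesssim M_1$, which is also clear if $M_1\sim R$. By \eqref{eq:flow}, $e^{-itH_\mu}$ is uniformly bounded in the new norms.

Multiplication by $e^{\pm i\vartheta}$, where $\vartheta=\frac12\langle Bx',x''\rangle$, is bounded in these norms as well, and
\[
e^{-i\vartheta}H_\mu e^{i\vartheta}=|D'+\tfrac a2J_0x'|^2+|D''+Bx'+\tfrac c2J_0x''|^2.
\]
Each derivative of this operator in $a$ or $B$ costs $O(M_1)$, and each derivative in $c$ costs $O(M_2)$. A derivative of $e^{\pm i\vartheta}$ in $B$ costs $O(M_1M_2)$. By Duhamel's formula, the derivatives of $\chi(\mu)e^{-itH_\mu}k^\mu$ cost $O(RM_1)$ in $a$ and $B$, and $O(RM_2)$ in $c$. We conclude as before.
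\end{proof}

\subsection{The lower bound}
Let $N=\lfloor R/K\rfloor$ and $t_j=R+jK$ for $0\le j<N$. Choose Rudin--Shapiro signs $\epsilon_j$. Then $N^{-1/2}\sum_j\epsilon_je^{-it_j\lambda}$ is uniformly bounded, and by Bernstein's inequality its $l$-th derivative is $O(R^l)$. Put
\[
F(\lambda)=N^{-1/2}\sum_j\epsilon_je^{-(1+it_j)\lambda},
\]
and let $\K$ be the kernel of $F(L)$. Clearly $\|\K\|_\infty\lesssim1$. The multiplier $F(\lambda)e^{\lambda/2}$ has $L^\infty_{s,\sloc}$-norm $O(R^s)$. Applying it to the heat kernel at time $1/2$, we see that the hypothesis of Theorem~\ref{thm:free}(1) gives
\begin{equation}\label{eq:hyp}
\|\K\|_p\lesssim R^s.
\end{equation}

Let $\chi(\mu)=\chi_1(a)\chi_2(RB)\chi_1(Rc)$. Here $\chi_1\ge0$ is a nonzero bump function supported in $[1/2,1]$, and $\chi_2$ is a bump function with $\chi_2(0)=1$. Put $\K_\chi=\chi(\U)\K$. Integration in $u_B$ amounts to setting $B=0$, and then \eqref{eq:Mehler} is the product of $p_z^a(x')$ and $p_z^c(x'')$, where
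\[
p_z^b(y)=\frac{b}{4\pi\sinh zb}\,e^{-\frac b4\coth(zb)|y|^2}.
\]
Moreover, $\int p_z^a\,dx'=1/\cosh za=2\sum_{l\ge0}(-1)^le^{-(2l+1)za}$. Therefore
\begin{equation}\label{eq:product}
\iint\K_\chi\,dx'\,du_B=N^{-1/2}\sum_j\epsilon_j\,C_j(x'',u_c)\sum_{l\ge0}\alpha_l\big(u_a-(2l+1)t_j\big),
\end{equation}
where
\begin{align*}
\alpha_l(s)&=\frac{(-1)^l}{\pi}\int\chi_1(a)e^{-(2l+1)a}e^{ias}\,da,\\
C_j(x'',u_c)&=\frac1{2\pi}\int\chi_1(Rc)\,p^c_{1+it_j}(x'')\,e^{icu_c}\,dc.
\end{align*}
The Schwartz seminorms of $\alpha_l$ decay exponentially in $l$, and $\alpha_0(0)>0$. For $|u_a-t_j|\le1$, all terms of \eqref{eq:product} are negligible except the one with index $j$ and $l=0$.

To estimate $C_j$, put $\tau=t_j/R\in[1,2]$ and $c=\sigma/R$. Then
\[
\coth((1+it_j)c)=-i\cot(\tau\sigma)+O(1/R),
\]
and the error bound holds for all $\sigma$-derivatives too. For $|y|\sim1$ this gives
\[
C_j(Ry,R^2\zeta)=R^{-2}\int e^{iR(\sigma\zeta+\frac14\sigma\cot(\tau\sigma)|y|^2)}A(\sigma,y)\chi_1(\sigma)\,d\sigma,
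\]
where $A$ is uniformly smooth and $|A|\sim1$. On $(0,\pi)$, the function $\sigma\cot\sigma$ has negative first and second derivatives. By stationary phase, $|C_j(Ry,R^2\zeta)|\sim R^{-5/2}$ on a set of measure $\sim1$ on which $|y|\sim1$ and $\zeta\sim1$. The integral of $|C_j|$ over the corresponding set of $(x'',u_c)$ is thus $\sim R^{3/2}$. Summing over the disjoint intervals $|u_a-t_j|\le1$, we find a constant $c_0>0$ such that
\[
\int_{\{u_c\ge2c_0R^2\}}|\K_\chi|\gtrsim N^{1/2}R^{3/2}\gtrapprox R^2.
\]

By Lemma~\ref{lem:free}, we may restrict this integral to $E(1,R)$. The operator $\chi(\U)$ is a convolution in $u$ with a function of $L^1$-norm $O(1)$, which is negligible outside $|u|\le KR$. Let $E'$ be the part of the dilate $3E(1,R)$ on which $u_c\ge c_0R^2$. Then
\[
\int_{E'}|\K|\gtrapprox R^2,\qquad|E'|\lessapprox R^9.
\]

On $E'$, the direction $u/|u|$ is within $O(K/R)$ of $e_3\wedge e_4$. The $SO(4)$-orbit of $e_3\wedge e_4$ has dimension four. So there are $\sim(R/K)^4$ pairwise disjoint rotated copies of $E'$. Their union $E''$ satisfies $|E''|\lessapprox R^{13}$, and $\int_{E''}|\K|\gtrapprox R^6$ because $\K$ is rotation invariant. Hölder's inequality and \eqref{eq:hyp} give
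\[
R^6\lessapprox R^{13(1-1/p)}R^s.
\]
Letting $R\to\infty$ and then $\eps\to0$ proves Theorem~\ref{thm:free}(1). Letting $p\to1$ gives $\varsigma(L)\ge6$.

\subsection{The upper bound}
By \cite[Theorem 4.6]{Ma12}, part (2) follows if $\|F(L)\|_{1\to1}\lesssim\|F\|_{L^2_s}$ for all $s>6$ and all $F$ supported in $[1/2,2]$. Decompose $\hat F$ dyadically. It then suffices to show
\begin{equation}\label{eq:upper}
\|F_R(L)\|_{1\to1}\lessapprox R^6\|g\|_2,\qquad\text{where }F_R(\lambda)=\psi(\lambda)\int_{-R}^Rg(t)e^{-it\lambda}\,dt.
\end{equation}

Take a smooth partition of unity in $\mu$ at scale $1/R$. Only pieces with $|\mu|\lesssim1$ matter. A rotation brings the center of any piece to the form $(a_0,0,c_0)$ with $|a_0|\ge|c_0|$. Lemma~\ref{lem:free} then applies with dyadic numbers
\[
M_1\sim\min\{R,1/|a_0|\},\qquad M_2\sim\min\{R,1/|c_0|\}.
\]
Let $\K_{M_1,M_2}$ be the part of the kernel of $F_R(L)$ that comes from all pieces with given $M_1,M_2$. It is negligible outside the union of all rotated copies of $E(M_1,M_2)$.

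A rotation within distance $M_1/M_2$ of $SO(2)\times SO(2)$ maps $E(M_1,M_2)$ into a fixed dilate of itself. So this union has measure
\[
\lessapprox(M_2/M_1)^4\cdot M_1^2M_2^2\,(RM_1)^5\,RM_2=R^6M_1^3M_2^7.
\]

Let $\pm ib_1,\pm ib_2$ be the eigenvalues of $J_\mu$, with $b_1\ge b_2\ge0$. On our pieces $b_1\lesssim1/M_1$ and $b_2\lesssim1/M_2$. The image of Lebesgue measure under $\mu\mapsto(b_1,b_2)$ is a multiple of $(b_1^2-b_2^2)^2\,db_1db_2$. The Laguerre expansion of the kernel (see \cite{MM14}) gives
\[
\|F_R(H_\mu)\delta_0\|_2^2=\frac{b_1b_2}{(2\pi)^2}\sum_{l_1,l_2\ge0}\big|F_R\big((2l_1+1)b_1+(2l_2+1)b_2\big)\big|^2.
\]
We integrate in $b_1$ first. Only terms with $(l_1+1)b_1\lesssim1$ and $(l_2+1)b_2\lesssim1$ are nonzero. Hence
\[
\|\K_{M_1,M_2}\|_2^2\lesssim\frac{\|F_R\|_2^2}{M_2}\sum_{l_1\ge0}\frac{\max\{M_1,l_1+1\}^{-5}}{l_1+1}\lessapprox M_1^{-5}M_2^{-1}\|g\|_2^2.
\]
By the Cauchy--Schwarz inequality,
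\[
\|\K_{M_1,M_2}\|_1\lessapprox R^3M_1^{-1}M_2^3\|g\|_2\le R^6\|g\|_2.
\]
Summing over the $O(\log^2R)$ pairs $(M_1,M_2)$ proves \eqref{eq:upper}, and hence Theorem~\ref{thm:free}. \qed

\end{document}
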